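\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
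\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fQ}{\mathfrak{Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Small Cohen--Macaulay modules in complexity two]{Small Cohen--Macaulay modules for graded rings of complexity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely generated maximal Cohen--Macaulay modules over multigraded domains whose dimension exceeds the rank of the grading by at most two. The degree zero part can be a ring of $S$-integers or any complete local ring with perfect residue field, other than a field of characteristic zero, over which counterexamples are known. This proves Hochster's small Cohen--Macaulay conjecture for three-dimensional graded domains of mixed characteristic and for Rees algebras over two-dimensional rings. The modules come from line bundles without cohomology on the reduced fibres of two-dimensional schemes.
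\end{abstract}

\maketitle

\section{Introduction}
A maximal Cohen--Macaulay module can replace a ring in many arguments that would otherwise need the ring itself to be Cohen--Macaulay. Hochster conjectured that every complete local domain has a finitely generated, or \emph{small}, such module \cite{Ho73}. In dimension at most two one can take the normalization.

The classical evidence in higher dimension comes from graded rings. Hochster proved that normal toric rings are Cohen--Macaulay \cite{Ho72}. Hartshorne and Peskine--Szpiro found a small Cohen--Macaulay module over every three-dimensional $\N$-graded domain whose degree zero part is a perfect field of characteristic $p$ (see \cite{Ho04}). Their proof uses the Frobenius, as do its extensions by Schoutens \cite{Sch19} and by Shimomoto and Tavanfar \cite{ST22}. The known examples in mixed characteristic are much more special; see e.g.\ \cite{Kat99} and the discussion in \cite{ST22}. In characteristic zero, the conjecture was recently disproved. Anghel found three-dimensional $\N$-graded domains over $\C$ without graded maximal Cohen--Macaulay modules \cite{An26a}, and the completions of such rings can fail to have any small Cohen--Macaulay module \cite{OAI26}; see also \cite{Che26} and the survey \cite{An26b}.

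We determine how far the conjecture survives for gradings of this size. Let $R$ be a domain that is graded by $\Z^k$ and finitely generated over $R_0$, and assume that the occurring degrees generate $\Z^k$. The \emph{complexity} of $R$ is $\dim R-k$. Toric rings over a field have complexity zero, while both the rings of Hartshorne and Peskine--Szpiro and those of Anghel have complexity two. It turns out that, up to complexity two, counterexamples occur only over a field of characteristic zero.

\begin{thm}\label{thm:main}
Let $R$ be a graded domain of complexity $c\leq 2$ such that $R_0$ is a complete local ring with perfect residue field. If $c=2$, assume that $R_0$ is not a field of characteristic zero. Then $R$ has a finitely generated graded maximal Cohen--Macaulay module. In particular, the completion of $R$ at every maximal ideal has a small Cohen--Macaulay module.
\end{thm}

This will be proven in Section \ref{sec:rings}. There is no bound on the dimension of $R$ and no condition on its singularities. Neither the exception nor the bound $c\leq 2$ can be removed (Remark \ref{rem:sharp}). The case where $R_0$ is a field of characteristic $p$ is a variant of the classical Frobenius argument. The main point is the case $\dim R_0\geq 1$, which to our knowledge was open in mixed characteristic and in equal characteristic zero already for $\dim R=3$. Two special cases are the following.

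\begin{cor}\label{cor:three}
Let $R$ be a three-dimensional $\Z$-graded domain with $R\neq R_0$, where $R_0$ is complete local with perfect residue field and is not a field. Then $R$ has a graded maximal Cohen--Macaulay module. This applies for example if $R_0=\Z_p$ or $R_0=\C[[t]]$.
\end{cor}

\begin{cor}\label{cor:rees}
Let $A$ be a two-dimensional complete local domain with perfect residue field and let $I_1,\dots,I_k$ be nonzero ideals. Then the Rees algebra $A[I_1y_1,\dots,I_ky_k]$ and the extended Rees algebra $A[I_1y_1,\dots,I_ky_k,y_1^{-1},\dots,y_k^{-1}]$ have graded maximal Cohen--Macaulay modules.
\end{cor}

We will also deduce the conjecture for all completed local rings of an affine variety that has a torus action of complexity two and a nonconstant invariant function (Corollary \ref{cor:tvar}).

Over a number ring one does not have to complete. A single module works at all primes.

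\begin{thm}\label{thm:global}
Let $R$ be a graded domain of complexity at most two such that $R_0$ is the ring of $S$-integers in a number field, with $S$ finite. Then $R$ has a finitely generated graded maximal Cohen--Macaulay module.
\end{thm}

Eisenbud, Schreyer and Weyman showed that every projective curve over a field carries an Ulrich sheaf \cite{ESW03}. Our construction gives such sheaves in arithmetic families, whatever the fibres look like.

\begin{cor}\label{cor:ulrich}
Let $A$ be a ring of $S$-integers or a complete discrete valuation ring with perfect residue field. Let $X$ be an integral scheme that is projective and flat of relative dimension one over $A$. Then there is an $A$-flat coherent sheaf $\EE$ with support $X$ that has no cohomology on any fibre. Thus, for every projective embedding of $X$, the sheaf $\EE(1)$ restricts to an Ulrich sheaf on every fibre.
\end{cor}

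The proofs go as follows. After a finite extension, $R$ is a ring of sections of globally generated line bundles on a normal scheme $X$ of dimension $c$ over $R_0$. If $c=2$ and $\dim R_0\geq1$, the fibres of $X$ are at most curves. By a theorem of Epp, a finite cover of $X$ has a generically reduced closed fibre. A reduced curve always carries a line bundle without cohomology, and line bundles lift from the fibre. The lift has no cohomology in the wrong degrees after twisting by \emph{any} globally generated line bundle or its inverse. This uniformity lets us treat all degrees of $R$ at once. We first compute the local cohomology cone by cone and then glue the cones in a degeneration of $R$. The method gives no bound on the rank of the modules and says nothing about rings without a grading.

Section \ref{sec:background} constructs the scheme $X$, and Section \ref{sec:existence} constructs the sheaves on it. In Section \ref{sec:depth}, we compute the depth of their modules of sections. Section \ref{sec:consequences} treats fields of characteristic $p$, deduces the results above and discusses examples.

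\subsection*{Conventions}
Rings are commutative and noetherian. A \emph{base ring} is either a complete local domain with perfect residue field or a ring of $S$-integers in a number field, with $S$ finite. A \emph{graded domain} is a domain $R$ that is graded by $\Lambda=\Z^k$ and finitely generated over $R_0$; we always assume that the degrees of its nonzero homogeneous elements generate $\Lambda$. An $R$-module $M$ is \emph{maximal Cohen--Macaulay} if it is finitely generated and $M_\p$ is nonzero of depth $\dim R_\p$ for every prime $\p$.

If $X$ is proper over $A$ and $\m\subset A$ is a maximal ideal, $H^i_\m(X,\GG)$ denotes cohomology with supports in the fibre over $\m$. For quasi-coherent $\GG$ it is computed by $R\Gamma_\m R\Gamma(X,\GG)$. A sheaf is \emph{acyclic} if all its cohomology groups vanish, including $H^0$.

\section{Background on graded rings and their models}\label{sec:background}
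In this section, $R$ is a graded domain of complexity $c$ whose degree zero part $A=R_0$ is a base ring. Its description by divisors is a version of the constructions of Demazure \cite{Dem88} and of Altmann and Hausen \cite{AH06}. We give proofs because we work over a ring and need all divisors to be Cartier.

\subsection{Dimension and depth}
The ring $A$ is excellent and all its maximal ideals have height $\dim A$. We will freely use the dimension formula: if $B\supset A$ is a finitely generated domain, then every prime of $B$ has height at most $\dim A+\trdeg_AB$, with equality for the maximal ideals lying over a maximal ideal of $A$.

Inverting all nonzero homogeneous elements of $R$ gives a group ring $K[\Lambda]=\bigoplus_u K\chi^u$ over a field $K$. As $A$ is a direct summand of $R$, there are primes of $R$ over every maximal ideal of $A$. Hence
\[ c=\dim A+\trdeg_AK. \]

\begin{lemma}\label{lem:basic}
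Let $B\supset A$ be a finitely generated domain.
\begin{enumerate}
\item If $B\subset B'$ is a finite extension of domains, every maximal Cohen--Macaulay $B'$-module is maximal Cohen--Macaulay over $B$.
\item Assume that $B$ is $\N$-graded with $B_0$ finite over $A$. Let $M$ be a nonzero, finitely generated, torsionfree graded $B$-module. If $H^i_{\m B+B_+}(M)=0$ for all $i<\dim B$ and all maximal ideals $\m$ of $A$, then $M$ is maximal Cohen--Macaulay.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the depth of a $B'$-module at a prime $\p$ of $B$ is the minimum of its depths at the primes above $\p$. These have the same height as $\p$ since $B$ is universally catenary.

In (2), the module $M$ has full support. By assumption it is Cohen--Macaulay at all maximal graded ideals, and hence at all graded primes. By \cite[Theorems 1.5.8 and 1.5.9]{BH93}, it is Cohen--Macaulay at all primes.
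\end{proof}

\subsection{The fan and the model}\label{sec:model}
Choose nonzero homogeneous generators $r_i=f_i\chi^{u_i}$, $1\leq i\leq m$, of the $A$-algebra $R$. Let $\Omega\subset\Lambda_\R$ be the cone generated by the $u_i$. It has dimension $k$, but it may contain lines.

For every hyperplane spanned by some of the $u_i$, choose an integral linear form with this kernel, and let $\HH$ be the set of these forms. Imposing one of the conditions $\ell\geq0$, $\ell\leq0$, $\ell=0$ for each $\ell\in\HH$ defines a cone without lines. Let $\Sigma$ be the fan of all such cones that lie in $\Omega$. Its support is $\Omega$, since the facets of $\Omega$ are spanned by some of the $u_i$. Two points $u,u'\in\Omega$ lie in a common cone of $\Sigma$ if and only if no $\ell\in\HH$ takes opposite signs on them. In this case, the smallest cone containing $u+u'$ contains both $u$ and $u'$.

\begin{prop}\label{prop:model}
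There is a normal integral scheme $X$ of dimension $c$, projective and dominant over $A$, whose function field $K'$ is finite over $K$, together with invertible subsheaves $\DD_u\subset K'$ for $u\in\Omega\cap\Lambda$ with the following properties.
\begin{enumerate}
\item We have $\DD_0=\OO_X$ and $\DD_u\DD_{u'}\subset\DD_{u+u'}$, with equality if $u$ and $u'$ lie in a common cone of $\Sigma$.
\item The sheaf $\DD_u$ is generated by finitely many global sections $g$ such that $g\chi^u$ is integral over $R$.
\item We have $R_u\subset H^0(X,\DD_u)\chi^u$.
\end{enumerate}
\end{prop}
\begin{proof}
For $u\in\Omega$, consider the vectors $a\in\R_{\geq0}^m$ with $\sum a_iu_i=u$. Call $a$ \emph{basic} if the $u_i$ with $a_i\neq0$ are linearly independent. Let $N$ be a positive common multiple of the nonzero $k\times k$-minors of the matrix $(u_i)$. If $u\in\Lambda$ and $a$ is basic, then $Na$ is integral.

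Let $K'$ be obtained from $K$ by adjoining an $N$-th root $g_i$ of every $f_i$. For basic $a$ as above, set $f^a=\prod g_i^{Na_i}$. The $N$-th power of $f^a\chi^u$ is a monomial in the $r_i$, so $f^a\chi^u$ is integral over $R$. Let $I_u\subset K'$ be the $A$-module generated by these finitely many $f^a$.

Let $U$ be a finite subset of $\Omega\cap\Lambda$ that contains generators of the monoid $\sigma\cap\Lambda$ for every $\sigma\in\Sigma$. Start with any integral projective $A$-scheme with function field $K'$, blow up the fractional ideals generated by the $I_u$ for $u\in U$, and normalize. This defines $X$. It has dimension $c$ by the dimension formula, and $I_u\OO_X$ is invertible for $u\in U$.

For a prime divisor $E$ on $X$ with valuation $v_E$, set
\[ \phi_E(u)=\min\Big\{\sum a_iv_E(f_i) \;:\; a\in\R_{\geq0}^m,\ \sum a_iu_i=u\Big\}. \]
If $b\in\N^m$ satisfies $\sum b_iu_i=0$, then $\prod f_i^{b_i}\in A$ and so $\sum b_iv_E(f_i)\geq0$. Thus the minimum exists, and it is attained at a basic vector. In particular, $I_u\OO_X$ has order $\phi_E(u)$ along $E$.

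The function $\phi_E$ is convex, positively homogeneous and continuous, because its epigraph is the cone generated by $(0,1)$ and the $(u_i,v_E(f_i))$. We claim that it is linear on every maximal cone $\sigma$ of $\Sigma$. Indeed, for $u$ in the interior of $\sigma$, the basic vectors correspond to those bases among the $u_i$ whose cone contains $u$, and this set of bases does not depend on $u$. So $\phi_E$ is there a minimum of linear functions. Being both concave and convex, it is linear.

Define $\DD_u$ as the sheaf of rational functions of order at least $\phi_E(u)$ along every $E$. If $u\in\sigma$ is written as a sum of elements $w$ of $U\cap\sigma$, then the product of the invertible sheaves $I_w\OO_X$ has order $\phi_E(u)$ along every $E$. As $X$ is normal, this product is $\DD_u$. Thus $\DD_u$ is invertible and (2) holds. Item (1) follows from the subadditivity and piecewise linearity of the $\phi_E$. Item (3) follows from (1) and $v_E(f_i)\geq\phi_E(u_i)$.
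\end{proof}

Fix such a model. For a nonzero torsionfree coherent sheaf $\EE$ on $X$, we set
\[ T=\bigoplus_{u\in\Omega\cap\Lambda}H^0(X,\DD_u)\chi^u,\qquad M=\bigoplus_{u\in\Omega\cap\Lambda}H^0(X,\EE\otimes\DD_u). \]
Then $T$ is a domain containing $R$, and $M$ is a torsionfree graded $T$-module. For $\sigma\in\Sigma$, let $T_\sigma$ and $M_\sigma$ be the parts with $u\in\sigma$.

Let $P_\sigma$ be the polynomial ring over $A$ with one variable for each of the generators in Proposition \ref{prop:model}(2), where $u$ runs through a finite set of nonzero generators of $\sigma\cap\Lambda$. It maps to $T_\sigma$, and by Proposition \ref{prop:model}(1) the sheaf of algebras
\[ \BB_\sigma=\bigoplus_{u\in\sigma\cap\Lambda}\DD_u \]
is a quotient of $\OO_X\otimes_AP_\sigma$.

\begin{lemma}\label{lem:finite}
The modules $T_\sigma$ and $M_\sigma$ are finite over $P_\sigma$. Moreover, $T$ and $M$ are finite over $R$, and $M\neq0$.
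\end{lemma}
\begin{proof}
We can view $\BB_\sigma$ and $\EE\otimes\BB_\sigma$ as coherent sheaves on $X\times_A\Spec P_\sigma$, which is proper over $P_\sigma$. This gives the first claim. It follows that $T$ and $M$ are finite over the $R$-algebra generated by the images of all $P_\sigma$, and this algebra is finite over $R$ by Proposition \ref{prop:model}(2).

Choose $w$ such that the ratios of nonzero elements of $R_w$ generate the field $K$ over $\Frac A$. Then $\DD_w$ defines a morphism $\varphi$ to a projective space over $A$ that is generically finite onto its image. Thus $\varphi_*\EE\neq0$, and $H^0(X,\EE\otimes\DD_{jw})=H^0(\varphi_*\EE(j))$ is nonzero for large $j$.
\end{proof}

\section{The existence of neutral sheaves}\label{sec:existence}
Throughout this section, $A$ is a base ring and $X$ is a normal integral scheme of dimension $c$ that is projective and dominant over $A$.

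\begin{defi}
A nonzero torsionfree coherent sheaf $\EE$ on $X$ is \emph{neutral} if for every globally generated line bundle $\NN$ and every maximal ideal $\m$ of $A$ we have
\begin{enumerate}
\item[(N1)] $H^i(X,\EE\otimes\NN)=0$ for $i>0$, and
\item[(N2)] $H^i_\m(X,\EE\otimes\NN^{-1})=0$ for $i<c$.
\end{enumerate}
\end{defi}

If $c=\dim A=1$, then $X$ is the spectrum of a Dedekind domain and $\OO_X$ is neutral. Our goal is the next case.

\begin{thm}\label{thm:neutral}
If $c=2$ and $\dim A\geq1$, then $X$ has a neutral sheaf.
\end{thm}

Under these hypotheses, all fibres of $X$ have dimension at most one, so (N1) only concerns $H^1$. By the projection formula, it suffices to find a line bundle satisfying (N1) and (N2) on a finite cover of $X$ and to push it forward.

\subsection{Curves over a field}
The following argument is classical for smooth curves. It only needs the curve to be reduced.

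\begin{lemma}\label{lem:curve}
Let $C$ be a reduced projective scheme of pure dimension one over an algebraically closed field, and let $C^\circ$ be a dense open subset of its smooth locus.
\begin{enumerate}
\item If $\LL_0$ is the inverse of an ample line bundle and $n=-\chi(\LL_0)$, there are points $x_1,\dots,x_n\in C^\circ$ such that $\LL_0(x_1+\dots+x_n)$ is acyclic.
\item If $\LL$ is an acyclic line bundle and $\NN$ is a globally generated line bundle, then $H^1(C,\LL\otimes\NN)=0$ and $H^0(C,\LL\otimes\NN^{-1})=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $C$ is reduced, we have $h^0(\LL_0)=0$ and $h^1(\LL_0)=n$. Suppose that a line bundle $\LL$ has $h^0(\LL)=0$ and $h^1(\LL)>0$. By duality, $\omega_C\otimes\LL^{-1}$ has a nonzero section. Since $\omega_C$ is torsionfree, this section is nonzero at some $x\in C^\circ$. Then $h^1(\LL(x))=h^1(\LL)-1$ and hence $h^0(\LL(x))=0$. Induction gives (1).

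For (2), choose a section of $\NN$ that is nonzero at all generic points. It defines injections $\LL\otimes\NN^{-1}\to\LL\to\LL\otimes\NN$ whose cokernels have finite support.
\end{proof}

\subsection{Removing multiplicities}
Let $V\subset B$ be a local inclusion of discrete valuation rings with fraction fields $F\subset L$ and residue fields $\kappa_V\subset\kappa_B$. We say that a finite extension $F'$ of $F$ \emph{removes the ramification} if for every compositum $LF'$ and every extension $v$ to $LF'$ of the valuation of $B$, a uniformizer of $v|_{F'}$ is a uniformizer of $v$.

Epp's theorem states that such an $F'$ exists if $\kappa_V$ has characteristic zero, or if it has characteristic $p$ and every element of $\bigcap_n\kappa_B^{p^n}$ is separable algebraic over $\kappa_V$; see \cite{Epp73}, \cite{Kuh03} and \cite[Tag 09F9]{Stacks}. To treat several $B$ at once, we need a small complement.

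\begin{lemma}\label{lem:epp}
Assume that $V$ is complete or of characteristic zero, that $\kappa_V$ is perfect, and that $\kappa_B$ is the function field of a curve over $\kappa_V$. Then there is a finite extension $F_1$ of $F$ such that every finite extension $F'$ of $F_1$ removes the ramification.
\end{lemma}
\begin{proof}
In characteristic $p$, a nonconstant element of $\kappa_B$ has a zero at some place, and so it is not a $p^n$-th power for large $n$. Thus Epp's theorem provides an extension $F_1$ that removes the ramification.

Let $F'\supset F_1$ be finite and let $v$ be a valuation on $LF'$ as above. Denote its valuation rings in $F_1$, $F'$ and $LF_1$ by $V_1$, $V'$ and $B_1$, and let $t'$ be a uniformizer of $V'$. The ring $D=B_1\otimes_{V_1}V'$ is noetherian, as $V'$ is a localization of a finite $V_1$-algebra. The element $t'$ is a nonzerodivisor on $D$, and
\[ D/t'D=\kappa_{B_1}\otimes_{\kappa_{V_1}}\kappa_{V'} \]
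is a product of fields because $\kappa_{V_1}$ is perfect. So the localizations of $D$ at primes containing $t'$ are discrete valuation rings with uniformizer $t'$. One of them maps by a local homomorphism to the valuation ring of $v$. This map is injective since it does not kill $t'$, and it is an isomorphism on fraction fields. Hence it is an isomorphism.
\end{proof}

\subsection{Complete local rings}
\begin{proof}[Proof of Theorem \ref{thm:neutral} if $A$ is complete local]
Let $\m$ and $\kappa$ be the maximal ideal and the residue field of $A$. By Cohen's structure theorem, there is a local inclusion $V\subset A$ of a complete discrete valuation ring with residue field $\kappa$. We take $V=W(\kappa)$ in mixed characteristic, and otherwise $V=\kappa[[t]]$ for some nonzero $t\in\m$.

\emph{Step 1: The cover.} The local rings of $X$ at the generic points of the curves in the closed fibre are discrete valuation rings, and Lemma \ref{lem:epp} applies to them. Choose a finite extension $F'$ of $\Frac V$ that removes the ramification of all of them. Let $V'$ be its valuation ring and $t'$ a uniformizer. Let $X'$ be the normalization of $X$ in a compositum of its function field with $F'$. This is a $V'$-scheme, and it is finite over $X$ by excellence.

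Let $W\subset X'$ be the divisor $t'=0$. It has no embedded points, as $X'$ is normal. Let $C$ be the union of the one-dimensional components of the closed fibre of $X'$, with its reduced structure; it may be empty. Then $C\subset W$, and by the choice of $F'$ these two schemes agree near the generic points of $C$. The closed points of $X'$ have codimension two. Thus the generic points of $W$ that lie in the closed fibre are exactly those of $C$.

\emph{Step 2: The line bundle.} The curve $C$ is geometrically reduced since the residue field of $V'$ is perfect. Let $C^\circ\subset C$ be a dense smooth open subset along which $W$ and $C$ agree, and let $\LL_0$ be the inverse of an ample line bundle on $X'$. Lemma \ref{lem:curve} gives geometric points $x_1,\dots,x_n$ of $C^\circ$. We replace $V'$ by a finite unramified extension and $X'$ by its base change so that these points become rational. Now $X'$ may be disconnected, but the conclusions of Step 1 still hold.

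The local ring of $X'$ at $x_j$ is regular with parameters $t',g_j$, where $g_j$ lifts a local parameter of $C$. Let $Z_j$ be the closure of the prime divisor defined by $g_j$ in this local ring. It is proper over $A$ with finite closed fibre, and so it is finite over $A$. As $Z_j$ is integral and $A$ is henselian, $x_j$ is its only closed point. Therefore $Z_j$ is a Cartier divisor with $\OO(Z_j)|_C=\OO_C(x_j)$. The line bundle $\LL=\LL_0(Z_1+\dots+Z_n)$ is thus acyclic on $C$.

\emph{Step 3: Condition (N1).} Let $\GG=\LL\otimes\NN$ with $\NN$ globally generated. The support of the kernel of $\GG|_W\to\GG|_C$ meets the closed fibre in finitely many points. It is therefore finite over $A$, and in particular affine. So $H^1(W,\GG|_W)$ injects into $H^1(C,\GG|_C)$, which vanishes by Lemma \ref{lem:curve}. Hence $t'$ acts surjectively on the finitely generated $A$-module $H^1(X',\GG)$. A power of $t'$ is a unit times an element of $\m$, so this module is zero by Nakayama's lemma.

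\emph{Step 4: Condition (N2).} Let $\GG=\LL\otimes\NN^{-1}$. We have $H^0_\m(X',\GG)=0$ since $t'$ is a nonzerodivisor on $\GG$. A section of $\GG|_W$ with support in the closed fibre vanishes at all generic points of $W$ outside $C$. It also vanishes at the generic points of $C$, because $H^0(C,\GG|_C)=0$ by Lemma \ref{lem:curve}. As $W$ has no embedded points, we get $H^0_\m(W,\GG|_W)=0$. By the exact sequence
\[ H^0_\m(W,\GG|_W)\to H^1_\m(X',\GG)\xrightarrow{t'}H^1_\m(X',\GG), \]
multiplication by $t'$ is injective on $H^1_\m(X',\GG)$. But every element of this group is killed by a power of $t'$, so the group vanishes.
\end{proof}

\subsection{Rings of integers}
Over a ring of $S$-integers, we have to choose the points $x_j$ in all fibres simultaneously. We use the following theorem of Rumely \cite{Rum86}, in the form given by Moret-Bailly \cite[Th\'eor\`eme 1.7]{MB89}. Let $A$ be a ring of $S$-integers and let $U\to\Spec A$ be separated, of finite type and surjective, with $U$ irreducible and with geometrically irreducible generic fibre. Then $U$ has a point with values in the integral closure of $A$ in a finite extension of $\Frac A$.

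\begin{proof}[Proof of Theorem \ref{thm:neutral} if $A$ is a ring of $S$-integers]
Replacing $A$ by $H^0(X,\OO_X)$, we may assume that the generic fibre of $X$ is smooth and geometrically connected. Only finitely many fibres are not smooth. Apply Lemma \ref{lem:epp} to the local rings of $X$ at their generic points, and let $F'$ be a number field containing all the resulting fields $F_1$. Let $A'$ be the integral closure of $A$ in $F'$, and let $X'$ be the normalization of $X\otimes_AA'$.

The fibres of $X'$ over $A'$ are generically reduced by the choice of $F'$. They have no embedded points since $X'$ is normal. Thus they are reduced, and even geometrically reduced since the residue fields are perfect.

Let $\LL_0$ be the inverse of an ample line bundle on $X'$, and let $-n$ be its Euler characteristic on the fibres. In the $n$-fold fibre product over $A'$ of the smooth locus of $X'$, consider the set $U$ of those $(x_1,\dots,x_n)$ for which $\LL_0(x_1+\dots+x_n)$ is acyclic on the fibre. It is open by semicontinuity, and it surjects onto $\Spec A'$ by Lemma \ref{lem:curve}. It is flat over $A'$ with geometrically irreducible generic fibre, and hence irreducible.

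So $U$ has a point over a larger ring of $S$-integers $A''$. This gives a line bundle $\LL$ on $X''=X'\otimes_{A'}A''$ that is acyclic on every fibre. Let $\NN$ be globally generated. By Lemma \ref{lem:curve}(2) and cohomology and base change, $R\Gamma(X'',\LL\otimes\NN)$ is concentrated in degree $0$, and $R\Gamma(X'',\LL\otimes\NN^{-1})$ is a projective $A''$-module placed in degree $1$. The first statement is (N1). The second implies (N2), since a projective $A''$-module has no $\m$-torsion.
\end{proof}

\section{Computing the depth}\label{sec:depth}
We return to the notation of Section \ref{sec:model}. In this section, the complexity $c$ is arbitrary.

\begin{thm}\label{thm:depth}
If $\EE$ is a neutral sheaf on the model $X$, then
\[ M=\bigoplus_{u\in\Omega\cap\Lambda}H^0(X,\EE\otimes\DD_u) \]
is a maximal Cohen--Macaulay $R$-module.
\end{thm}

We fix a neutral sheaf $\EE$ and a maximal ideal $\m$ of $A$.

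\subsection{A single cone}
Let $\sigma\in\Sigma$ be a cone of dimension $d$ with relative interior $\sigma^\circ$, and set $\Lambda_\sigma=\Lambda\cap\R\sigma$. We recall the local cohomology of $\Z[\sigma\cap\Lambda]$ with respect to the ideal of nonconstant monomials. It vanishes outside degree $d$. In degree $d$, it is the quotient of $\Z[\Lambda_\sigma]$ that is free on the monomials $\chi^{-u}$ with $u\in\sigma^\circ\cap\Lambda$. Over a field, this is due to Hochster, Danilov and Stanley; see \cite[Sections 6.2 and 6.3]{BH93}. The statement over $\Z$ follows, because each graded piece of the \v{C}ech complex is a bounded complex of finitely generated free abelian groups.

Let $T_{\sigma,+}\subset T_\sigma$ be the ideal spanned by the pieces with $u\neq0$.

\begin{prop}\label{prop:cone}
We have $H^i_{\m T_\sigma+T_{\sigma,+}}(M_\sigma)=0$ for $i<c+d$.
\end{prop}
\begin{proof}
Let $\fa\subset P_\sigma$ be the ideal of the variables. Since $T_\sigma$ is finite over $P_\sigma$, the ideals $\fa T_\sigma$ and $T_{\sigma,+}$ have the same radical.

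By Proposition \ref{prop:model}(1), the assignment $u\mapsto\DD_u$ extends from $\sigma\cap\Lambda$ to a homomorphism from $\Lambda_\sigma$ to the group of invertible subsheaves of $K'$. Trivializing these locally on $X$ identifies $\BB_\sigma$ with $\OO_X[\sigma\cap\Lambda]$ and $\fa\BB_\sigma$ with the ideal of nonconstant monomials. A change of trivialization rescales the monomials in $\OO_X[\Lambda_\sigma]$. The description above therefore glues to an isomorphism
\[ R\Gamma_\fa(\EE\otimes\BB_\sigma)\cong\bigoplus_{u\in\sigma^\circ\cap\Lambda}\EE\otimes\DD_u^{-1}[-d]. \]

The $\DD_u$ are globally generated, so (N1) gives $R\Gamma(X,\EE\otimes\BB_\sigma)=M_\sigma$. The functors $R\Gamma_\fa$ and $R\Gamma_\m$ are given by finite \v{C}ech complexes and commute with $R\Gamma(X,-)$. We obtain
\[ H^i_{\m+\fa}(M_\sigma)\cong\bigoplus_{u\in\sigma^\circ\cap\Lambda}H^{i-d}_\m(X,\EE\otimes\DD_u^{-1}). \]
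This vanishes for $i-d<c$ by (N2).
\end{proof}

\subsection{Gluing the cones}
The $M_\sigma$ are in general not $T$-modules. They become quotients of $M$ after a degeneration, of the kind that breaks a toric variety into a union of smaller ones (cf.\ \cite{Ale02}). Set
\[ h(u)=\sum_{\ell\in\HH}|\ell(u)|. \]
Then $h(u)>0$ for $u\neq0$. For $u,u'\in\Omega$ we have $h(u+u')\leq h(u)+h(u')$, with equality if and only if $u$ and $u'$ lie in a common cone of $\Sigma$. With a new variable $z$, define
\[ \widetilde T=\bigoplus_u\bigoplus_{j\geq h(u)}T_uz^j,\qquad \widetilde M=\bigoplus_u\bigoplus_{j\geq h(u)}M_uz^j. \]
As $h$ is linear on each cone, Lemma \ref{lem:finite} shows that $\widetilde T$ is a finitely generated $A$-algebra and that $\widetilde M$ is a nonzero, finitely generated, torsionfree $\widetilde T$-module. The domain $\widetilde T$ has dimension $c+k+1$. It is $\N$-graded by $j$, and its degree zero part $H^0(X,\OO_X)$ is finite over $A$. Set $\fQ=\m\widetilde T+\widetilde T_+$.

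We identify $\overline M=\widetilde M/z\widetilde M$ additively with $M$. An element of $T_uz^{h(u)}$ acts on $M_{u'}\subset\overline M$ as before if $u$ and $u'$ lie in a common cone, and by zero otherwise.

Let $\Pi\subset\Omega$ be a union of cones of $\Sigma$. If $u$ and $u'$ lie in a common cone and $u+u'\in\Pi$, then $u,u'\in\Pi$. So the $M_u$ with $u\notin\Pi$ span a submodule of $\overline M$, and we denote the quotient by $\overline M_\Pi$. For a single cone, $\overline M_\sigma$ is $M_\sigma$. Here $\widetilde T$ acts through the evident surjection onto $T_\sigma$, which maps $\fQ$ onto $\m T_\sigma+T_{\sigma,+}$.

\begin{lemma}\label{lem:glue}
If $\Pi$ is a nonempty convex union of cones of $\Sigma$, then $H^i_\fQ(\overline M_\Pi)=0$ for $i<c+\dim\Pi$.
\end{lemma}
\begin{proof}
We use induction on the number of cones in $\Pi$. Assume first that no $\ell\in\HH$ takes both signs on $\Pi$. Let $\sigma$ be the smallest cone of $\Sigma$ containing a given relative interior point of $\Pi$. Then $\Pi\subset\sigma$ by the assumption on the signs, and $\sigma\subset\Pi$ because $\Pi$ is a union of cones. So Proposition \ref{prop:cone} applies.

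Otherwise, choose $\ell$ taking both signs on $\Pi$. Let $\Pi_+$, $\Pi_-$ and $\Pi_0$ be the parts of $\Pi$ where $\ell\geq0$, $\ell\leq0$ and $\ell=0$. These are smaller convex unions of cones, with $\dim\Pi_\pm=\dim\Pi$ and $\dim\Pi_0=\dim\Pi-1$. The claim follows from the long exact sequence associated with
\[ 0\to\overline M_\Pi\to\overline M_{\Pi_+}\oplus\overline M_{\Pi_-}\to\overline M_{\Pi_0}\to0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Taking $\Pi=\Omega$ in Lemma \ref{lem:glue}, we get $H^i_\fQ(\overline M)=0$ for $i<c+k$. Since $z\in\fQ$ is a nonzerodivisor on $\widetilde M$, it follows that $H^i_\fQ(\widetilde M)=0$ for $i<c+k+1$. This holds for every $\m$, and so $\widetilde M$ is maximal Cohen--Macaulay over $\widetilde T$ by Lemma \ref{lem:basic}(2).

Inverting $z$, we see that $M[z^{\pm1}]$ is maximal Cohen--Macaulay over $T[z^{\pm1}]$. By faithful flatness, $M$ is maximal Cohen--Macaulay over $T$. Lemmas \ref{lem:finite} and \ref{lem:basic}(1) show that it is so over $R$.
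\end{proof}

\section{Consequences for graded rings}\label{sec:consequences}
It remains to treat fields of characteristic $p$ and to put the cases together.

\subsection{Results over a field}
The following proof is the one of Hartshorne and Peskine--Szpiro \cite{Ho04}, with one change. The non-Cohen--Macaulay locus need not be isolated, so we count degrees instead of lengths.

\begin{prop}\label{prop:charp}
Let $R$ be a graded domain of complexity at most two such that $R_0$ is a perfect field of characteristic $p$. Then $R$ has a graded maximal Cohen--Macaulay module.
\end{prop}
\begin{proof}
By Lemma \ref{lem:basic}(1), we may replace $R$ by its normalization, which is again graded. Write $R$ as a graded quotient of codimension $e$ of a polynomial ring $P$ over $R_0$.

For $i\neq e$, the graded $R$-module $E^i=\Ext^i_P(R,P)$ is supported on the non-Cohen--Macaulay locus. It has a finite filtration whose quotients are shifts of modules $R/\p$, with $\p$ a graded prime in this locus. As $R$ is normal, such a $\p$ has height at least three, and so $\dim R/\p\leq k-1$. The degrees occurring in $R/\p$ thus generate a subgroup of rank at most $k-1$. Hence there is a constant $b$ such that for every power $q$ of $p$, the degrees occurring in the modules $E^i$ with $i\neq e$ meet at most $bq^{k-1}$ classes in $\Lambda/q\Lambda$.

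The finite $R$-module $R^{1/q}$ is graded by $\frac1q\Lambda$. It splits into $q^k$ summands $M_\gamma$ according to the class $\gamma\in\frac1q\Lambda/\Lambda$ of the degree. They are all nonzero, since the monoid of degrees of $R$ generates $\Lambda$ as a group and so surjects onto $\Lambda/q\Lambda$.

The module $P^{1/q}$ is free over $P$, and $\Hom_P(P^{1/q},P)$ is graded free of rank one over $P^{1/q}$. Therefore $\Ext^i_P(R^{1/q},P)\cong(E^i)^{1/q}$ up to a shift that does not depend on $i$. The summand $\Ext^i_P(M_\gamma,P)$ is the part with degrees in $-\gamma$. For $q>b$, we thus find a class $\gamma$ with $\Ext^i_P(M_\gamma,P)=0$ for all $i\neq e$. The torsionfree module $M_\gamma$ is then maximal Cohen--Macaulay, and after a shift it is graded by $\Lambda$.
\end{proof}

\subsection{Results over rings}\label{sec:rings}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A=R_0$. If $c=2$ and $\dim A\geq1$, we combine Proposition \ref{prop:model} with Theorems \ref{thm:neutral} and \ref{thm:depth}. If $c=2$ and $A$ is a field, we use Proposition \ref{prop:charp}.

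If $c\leq1$, consider $A'=A[[y_1,\dots,y_{2-c}]]$ and $R'=R\otimes_AA'$. Every $R_u$ is a finitely generated $A$-module, so $R'$ embeds into $R[[y_1,\dots,y_{2-c}]]$ and is a domain. It has complexity two and $\dim R'_0\geq1$. By the first case, it has a graded maximal Cohen--Macaulay module $M'$. The $y_i$ form a regular sequence in $R'$ with quotient $R$, and so $M'/(y_1,\dots,y_{2-c})M'$ is maximal Cohen--Macaulay over $R$.

The last claim of the theorem holds because completion preserves depth and dimension.
\end{proof}

The rings in Corollaries \ref{cor:three} and \ref{cor:rees} have complexity two, so these corollaries are special cases.

\begin{proof}[Proof of Theorem \ref{thm:global}]
The complexity is one or two. The model $X$ has a neutral sheaf, namely $\OO_X$ in the first case and the one from Theorem \ref{thm:neutral} in the second. Now apply Theorem \ref{thm:depth}.
\end{proof}

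\begin{proof}[Proof of Corollary \ref{cor:ulrich}]
Let $\EE$ be the pushforward of a neutral sheaf on the normalization of $X$. It is torsionfree, hence flat over $A$, and it has support $X$. Take $\NN=\OO$ in the definition of neutrality. By (N1), $R\Gamma(X,\EE)$ is a finitely generated $A$-module in degree zero. By (N2), it has no local cohomology in degrees $0$ and $1$ at any maximal ideal. As $\dim A=1$, it vanishes. By base change, $\EE$ is acyclic on every fibre. On a curve, this is the condition for $\EE(1)$ to be an Ulrich sheaf \cite[Proposition 2.1]{ESW03}.
\end{proof}

\begin{cor}\label{cor:tvar}
Let $Z$ be an affine variety over an algebraically closed field, with an effective torus action whose general orbits have codimension two. Assume that there is a nonconstant invariant regular function on $Z$. Then $\widehat{\OO}_{Z,x}$ has a small Cohen--Macaulay module for every closed point $x$.
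\end{cor}
\begin{proof}
The ring $R=\OO(Z)$ is a graded domain of complexity two, and $R_0$ is not a field. Let $\widehat R_0$ be the completion of $R_0$ at the image of $x$. The point $x$ defines a maximal ideal of $R\otimes_{R_0}\widehat R_0$ with completed local ring $\widehat{\OO}_{Z,x}$.

Choose a minimal prime of $R\otimes_{R_0}\widehat R_0$ such that the quotient $R'$ has dimension $\dim Z$ at $x$. This prime is graded, and it meets $R$ trivially by flatness. So $R'$ is a graded domain containing $R$, and $R'_0$ is a complete local ring that is not a field. By the dimension formula, $\dim R'=\dim Z$, so $R'$ has complexity two. Complete the module from Theorem \ref{thm:main} at $x$.
\end{proof}

\subsection{Examples and sharpness}
Rings covered by our theorems can fail to be Cohen--Macaulay for arithmetic reasons.

\begin{example}
For $n\geq5$, the ring of modular forms for $\Gamma_1(n)$ over $\Z[\frac1n]$ is a three-dimensional graded domain. Meier proved that it is Cohen--Macaulay exactly when all modular forms of weight one modulo primes not dividing $n$ lift to characteristic zero, and that this fails for $n=65$ \cite[Section 5.3 and Appendix C]{Mei22}. By Theorem \ref{thm:global}, the ring has a graded maximal Cohen--Macaulay module for every $n$.
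\end{example}

\begin{remark}\label{rem:sharp}
Let $R^\circ$ be a three-dimensional $\N$-graded domain with $R^\circ_0=\C$ and without graded maximal Cohen--Macaulay modules, as in \cite[Corollary 1.4]{An26a}. The ring $R^\circ[y_2,\dots,y_k]$ is graded by $\Z^k$ and has complexity two. It has no such module either, as we could reduce one modulo the $y_i$. So the exception in Theorem \ref{thm:main} is needed for every $k\geq1$.

In complexity three, the theorem fails even over discrete valuation rings. In equal characteristic zero, take $R^\circ\otimes_\C\C[[y]]$. For mixed characteristic, fix an isomorphism $\C\cong\overline{\Q}_p$ and descend $R^\circ$ to a finite extension $F$ of $\Q_p$. Homogeneous generators of positive degree then generate a four-dimensional graded domain over $\OO_F$. A graded maximal Cohen--Macaulay module over it would give one over $R^\circ$ by inverting $p$ and extending scalars.
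\end{remark}

\end{document}
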